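\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\PSL}{\mathrm{PSL}}

\title{Thompson's Conjecture for the Finite Classical Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finite simple groups, products of conjugacy classes, Gauss decomposition, Frobenius formula.}

\begin{document}

\begin{abstract}
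Thompson's conjecture asserts that every finite non-abelian simple group is the square of one of its conjugacy classes. In this paper we prove it for all the simple classical groups, in every rank and over every finite field. For this purpose, we cut a group element along a Gauss decomposition, following Ellers and Gordeev, and we factor the resulting pieces by means of a new covering theorem for irreducible classes of general linear groups. As a consequence, the conjecture is reduced to the finitely many exceptional groups of Lie type over fields with at most eight elements, for which a computer verification by L\"ubeck has been reported.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Gamma$ be a finite non-abelian simple group and let $C\subseteq \Gamma$ be a conjugacy class. The set $C^2=\{xy : x,y\in C\}$ is a union of conjugacy classes, and a conjecture of J.~G.~Thompson predicts that $C$ can always be chosen so that
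$$
C^2=\Gamma .
$$
Such a class is closed under inversion, so every element of $\Gamma$ is then a commutator. In this way, Thompson's conjecture strengthens Ore's conjecture, whose proof was completed by Liebeck, O'Brien, Shalev and Tiep in \cite{LOST}. We refer to \cite{Malle} for a survey of both problems.

The conjecture is known for the alternating groups \cite{Hsu,Bertram}, for the sporadic groups \cite{NPC} and for the simple groups of order less than $10^6$ \cite{Karni}. For groups of Lie type, two methods have been used. The first one is based on matrix factorizations. With it, Lev settled the case of $\PSL_n(q)$ in \cite{Lev93}, and Ellers and Gordeev proved in \cite{EG} that the conjecture holds for every group of Lie type with $q>8$, with better bounds for some families. More recently, Nielsen treated the projective symplectic groups \cite{Nielsen}. However, the argument of \cite{EG} relies on classes with enough eigenvalues in the ground field, through the product theorem of \cite{Lev94}, and the smallest fields do not provide them.

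The second method is based on the character formula of Frobenius. Following the strategy of Malle, Saxl and Weigel \cite{MSW}, Guralnick and Malle showed that the non-trivial elements of $\Gamma$ are always covered by a product of two classes \cite{GM}. A single class is much harder to handle, since many characters contribute to the formula. By means of new character bounds, Larsen and Tiep proved Thompson's conjecture for all simple groups of sufficiently large order \cite{LT1,LT2}. This leaves open the unitary and orthogonal groups over small fields whose rank lies below their threshold.

In this paper, we combine the two methods in order to remove every restriction on the rank and on the field. The main result is the following (Theorem \ref{thm:main}).

\begin{thm*}
Every finite simple classical group is the square of one of its conjugacy classes.
\end{thm*}

The idea is to use characters only after the problem has been moved to a Levi subgroup. There we may choose general linear factors of prime degree, for which the formula of Frobenius has so few terms that it can be evaluated over any field. In particular, no character estimates for the unitary, symplectic or orthogonal groups are needed.

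The paper is divided into four sections. Section \ref{sec:review} reviews the Gauss decomposition and the characters of $\GL_m(Q)$. Section \ref{sec:linear} contains the new covering results, the main one being the following (Theorem \ref{thm:prime}).

\begin{thm*}
Let $m$ be a prime and let $a,b\in\GL_m(Q)$ have irreducible characteristic polynomials, with $\det(ab)=1$. Suppose that no product of an eigenvalue of $a$ and an eigenvalue of $b$ lies in $\FF_Q$. Then every non-scalar $l\in\SL_m(Q)$ is the product of a conjugate of $a$ and a conjugate of $b$, unless $(m,Q)=(3,2)$ and $l$ is regular unipotent.
\end{thm*}

In Section \ref{sec:reduction}, we explain how such factorizations lift to a classical group. This reduction is due to Ellers and Gordeev \cite{EG}, and we only adapt it to the classes that we need. Finally, in Section \ref{sec:classes} we construct these classes. The new cases are the orthogonal and the unitary ones. We include a short proof of the symplectic case for completeness, and we quote the known results for $\PSL_n(q)$ and for the single group $\SU_3(3)$. Together with the results above and the classification of finite simple groups, this gives the following.

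\begin{cor*}
Thompson's conjecture holds for every finite non-abelian simple group, except possibly for the finitely many exceptional groups of Lie type with $q\le 8$.
\end{cor*}

According to \cite{Malle}, L\"ubeck has verified the conjecture for the exceptional groups in unpublished computations. Granting them, Thompson's conjecture holds in full. We have not repeated those computations, and none of the statements of this paper depends on them.

\section{Review of Gauss decompositions and characters}\label{sec:review}

\subsection{Classical groups}

Let $V$ be a finite dimensional vector space over a field $\FF$, with a non-degenerate alternating, hermitian or quadratic form. We take $\FF=\FF_{q^2}$ in the hermitian case and $\FF=\FF_q$ otherwise. A quadratic form is required to have non-degenerate polar form, so $q$ is odd if its dimension is odd. We denote by $I(V)$ the isometry group, and by $G$ one of the groups
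$$
\Sp(V)\ \ (\dim V\ge4),\qquad \SU(V)\ \ (\dim V\ge 3),\qquad \Omega(V)\ \ (\dim V\ge7),
$$
other than $\Sp_4(2)$ and $\SU_3(2)$. Every finite simple classical group is isomorphic to some $\PSL_n(q)$ or to some $G/Z(G)$. For the standard facts about these groups, see \cite{KL}.

We will use the Gauss decomposition with prescribed semisimple part of Ellers and Gordeev, in the case where that part is trivial. It holds over every finite field; see \cite{EG} and, for a uniform proof, \cite{CEG}.

\begin{thm}[Ellers--Gordeev]\label{thm:gauss}
Let $N^+$ and $N^-$ be the unipotent radicals of two opposite Borel subgroups of $G$. Every non-central element of $G$ is conjugate in $G$ to an element of $N^-N^+$.
\end{thm}

\subsection{Characters of general linear groups}

Let $Q$ be a power of a prime $p$ and let $m\ge2$. We denote by $C_a$ the conjugacy class of $a\in\GL_m(Q)$, and we say that $a$ is \emph{irreducible} if its characteristic polynomial is so. By the formula of Frobenius, the number of factorizations $l=xy$ with $x\in C_a$ and $y\in C_b$ is a positive multiple of
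$$
S(a,b;l)=\sum_{\chi}\frac{\chi(a)\chi(b)\overline{\chi(l)}}{\chi(1)},
$$
where $\chi$ runs over the irreducible characters of $\GL_m(Q)$. Hence $l\in C_aC_b$ if and only if $S(a,b;l)\neq0$.

Let $\Theta$ be an orbit of characters of $\FF_{Q^m}^*$ under $\theta\mapsto\theta^Q$, of size $d\mid m$. For $0\le k<m/d$, let $\chi_{\Theta,k}$ be the irreducible character of $\GL_m(Q)$ attached to $\Theta$ and to the hook partition $(m/d-k,1^k)$. The following facts are part of Green's theory \cite{Green}; see also \cite[Chapter IV]{Macdonald} and \cite[Section 4]{LRS}.

\begin{itemize}
\item[(G1)] If $a$ is irreducible with eigenvalue $\alpha$, then $\chi_{\Theta,k}(a)=\pm\sum_{\theta\in\Theta}\theta(\alpha)$, with a sign that does not depend on $a$. All the other irreducible characters vanish at $a$.

\item[(G2)] The value of $\chi_{\Theta,k}$ at a given unipotent element depends only on $d$ and $k$. Its degree is at least $D_d=\prod_{1\le i\le m,\ d\nmid i}(Q^i-1)$.

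\item[(G3)] The characters with $d=1$ are the $(\psi\circ\det)\chi_k$, where $\psi$ is a character of $\FF_Q^*$ and
$$
\chi_k=\sum_{J\subseteq\{1,\dots,k\}}(-1)^{k-|J|}\pi_J .
$$
Here $\pi_J$ is the permutation character on the flags of subspaces whose set of dimensions is $J$.

\item[(G4)] If $d>1$, the representation with character $\chi_{\Theta,k}$ has no non-zero vector fixed by the unipotent radical of the stabilizer of a line.

\item[(G5)] If $d=m$, the character $\chi=\chi_{\Theta,0}$ is cuspidal. It vanishes at $l$ unless the characteristic polynomial of $l$ is a power of an irreducible one. If $z\in\FF_Q^*$ and $u$ is unipotent with $r$ Jordan blocks, then, for $\theta\in\Theta$,
$$
\frac{\chi(zu)}{\chi(1)}=\frac{(-1)^{m-r}\,\theta(z)}{\prod_{i=r}^{m-1}(Q^i-1)} .
$$
\end{itemize}

Semisimple elements are covered by an argument of Gow \cite{Gow}. Since it is usually stated for simple groups, we repeat it for $\GL_m(Q)$.

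\begin{lem}[Gow]\label{lem:gow}
Let $a,b\in \GL_m(Q)$ be irreducible with $\det(ab)=1$. Then $C_aC_b$ contains every non-scalar semisimple element $l\in\SL_m(Q)$.
\end{lem}

\begin{proof}
We have $|C_l|\,S(a,b;l)=\sum_\chi\chi(a)\chi(b)\,\omega_\chi$, where $\omega_\chi=|C_l|\chi(l^{-1})/\chi(1)$ is an algebraic integer. We reduce this sum modulo a prime ideal above $p$.

The characters of defect zero are the $Q-1$ twists of the Steinberg character, and every other $p$-block has a Sylow subgroup as its defect group \cite{Dagger,Humphreys}. The centralizer of $l$ contains no Sylow $p$-subgroup. Hence, by Brauer's min-max theorem, $\omega_\chi\equiv0$ whenever $\chi$ has positive defect. At a semisimple element, the Steinberg character equals, up to sign, the $p$-part of the order of the centralizer. Therefore, each of its twists contributes the same term $\pm|C_l|_{p'}$. The sum is congruent to $\pm(Q-1)|C_l|_{p'}$, so it is not zero.
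\end{proof}

\section{Products of irreducible classes of general linear groups}\label{sec:linear}

In this section we deal with the elements that are not semisimple. If $a,b$ are irreducible and $\det(ab)=\det l=1$, then by (G1) and (G3) the characters with $d=1$ contribute $(Q-1)H(l)$ to $S(a,b;l)$, where
$$
H(l)=\sum_{k=0}^{m-1}\frac{\chi_k(l)}{\chi_k(1)} .
$$

\subsection{Positivity of the hook sum}

The key point is that $H(l)$ is positive even for $Q=2$.

\begin{prop}\label{prop:hook}
If $l\in\GL_m(Q)$ is not semisimple, then $H(l)>0$. If $l$ is a scalar multiple of a unipotent element, then $H(l)\ge1$.
\end{prop}

\begin{proof}
Let $\mu$ be the M\"obius function of the lattice of $l$-invariant subspaces, and set $P(t)=\sum_X\mu(0,X)\,t^{\dim X}$. Since $\pi_J(l)$ counts invariant flags, (G3) and Hall's expression of $\mu$ as an alternating count of chains give $(-1)^k\chi_k(l)=\sum_{\dim X\le k}\mu(0,X)$.

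Only semisimple submodules $X$ contribute to $P$. For a monic irreducible polynomial $\varphi$ of degree $d_\varphi$, let $r_\varphi$ be the number of elementary divisors of $l$ that are powers of $\varphi$. The semisimple submodules form the product of the subspace lattices of vector spaces of dimensions $r_\varphi$ over the fields with $Q^{d_\varphi}$ elements. Hence, by the $Q$-binomial theorem,
\begin{equation}\label{eq:hook}
P(t)=\prod_\varphi\prod_{i=0}^{r_\varphi-1}\bigl(1-Q^{id_\varphi}t^{d_\varphi}\bigr),
\qquad
\sum_{k=0}^{m-1}(-1)^k\chi_k(l)\,t^k=\frac{P(t)}{1-t}.
\end{equation}
Let $e_k$ be the $k$-th elementary symmetric polynomial. If $l$ is a scalar multiple of a unipotent element with $r$ Jordan blocks, then \eqref{eq:hook} gives $\chi_k(l)=e_k(Q,\dots,Q^{r-1})\ge0$. This proves the second assertion, and it also shows that $\chi_k(1)=e_k(Q,\dots,Q^{m-1})$.

Now suppose that $l$ is not semisimple, so that $\deg P\le m-1$. Write $f\ll f'$ if each coefficient of $f$ is bounded in absolute value by the corresponding coefficient of $f'$. List the factors of $P$ grouped by $\varphi$, with $i$ increasing in each group. The first one has the form $1-t^d$, and
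$$
(1-t^d)/(1-t)\ll\prod_{j=1}^{d-1}(1+Q^jt).
$$
Any later factor $1-Q^{id}t^d$ is preceded by factors of total degree $e\ge id$, and it satisfies
$$
1-Q^{id}t^d\ll\prod_{j=e}^{e+d-1}(1+Q^jt).
$$
Multiplying these bounds, we obtain $P(t)/(1-t)\ll\prod_{j=1}^{m-2}(1+Q^jt)$. Thus, for $1\le k\le m-1$,
$$
\frac{|\chi_k(l)|}{\chi_k(1)}\le\frac{e_k(Q,\dots,Q^{m-2})}{e_k(Q,\dots,Q^{m-1})}=\frac{Q^{m-1-k}-1}{Q^{m-1}-1}<Q^{-k}.
$$
Therefore $H(l)>1-\sum_{k\ge1}Q^{-k}\ge0$.
\end{proof}

\subsection{Prime degree}

When $m$ is prime, the only other characters involved are the cuspidal ones, and their contribution can be computed exactly.

\begin{thm}\label{thm:prime}
Let $m$ be a prime and let $a,b\in\GL_m(Q)$ be irreducible with $\det(ab)=1$. Suppose that no product of an eigenvalue of $a$ and an eigenvalue of $b$ lies in $\FF_Q$. Then $C_aC_b$ contains every non-scalar $l\in\SL_m(Q)$, unless $(m,Q)=(3,2)$ and $l$ is regular unipotent.
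\end{thm}

\begin{proof}
By Lemma \ref{lem:gow}, we may suppose that $l$ is not semisimple. If $l$ is not a scalar multiple of a unipotent element then, as $m$ is prime, its characteristic polynomial is not a power of an irreducible one. In that case (G5) gives $S(a,b;l)=(Q-1)H(l)>0$.

So let $l=zu$, where $u$ is unipotent with $r<m$ Jordan blocks and $z^m=1$. Let $\alpha$ and $\beta$ be eigenvalues of $a$ and $b$. By (G1) and (G5), the cuspidal characters contribute
$$
\frac{(-1)^{m-r}}{\prod_{i=r}^{m-1}(Q^i-1)}\ \sum_{\theta\ne\theta^Q}\ \sum_{j=0}^{m-1}\theta\bigl(\alpha\beta^{Q^j}z^{-1}\bigr).
$$
By hypothesis, none of the elements $\alpha\beta^{Q^j}z^{-1}$ equals $1$, so the double sum would vanish if it were taken over all $\theta$. These elements have norm $1$ over $\FF_Q$, so each of the $Q-1$ characters with $\theta=\theta^Q$ takes the value $1$ on them. Hence the double sum is $-m(Q-1)$, and
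$$
\frac{S(a,b;l)}{Q-1}=H(l)-\frac{(-1)^{m-r}\,m}{\prod_{i=r}^{m-1}(Q^i-1)} .
$$
Recall that $H(l)\ge1$. If $m-r$ is odd, the right hand side is positive. If $m-r$ is even, then $m\ge3$ and the denominator is at least $(Q^{m-1}-1)(Q^{m-2}-1)$. This exceeds $m$ unless $(m,Q)=(3,2)$, and in that case $r=1$.
\end{proof}

\subsection{Two composite degrees over the field with two elements}

Prime degrees are not enough for the orthogonal groups over $\FF_2$, so we treat two further cases.

\begin{prop}\label{prop:small}
Let $m\in\{4,6\}$ and let $a\in\GL_m(2)$ be irreducible of order $2^m-1$. Then $\GL_m(2)=C_aC_a\cup C_aC_{a^{-1}}$.
\end{prop}

\begin{proof}
The identity lies in $C_aC_{a^{-1}}$, and Lemma \ref{lem:gow} covers the other semisimple elements. The companion matrices $A\in C_a$ and $A'\in C_{a^{-1}}$ are distinct and agree on a hyperplane. Hence $A'^{-1}A$ is a transvection, and so $C_aC_a$ contains all the transvections.

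For the remaining elements $l$, we will show that the average
$$
T(l)=\frac{S(a,a;l)+S(a,a^{-1};l)}{2}=\sum_{\Theta,k}w_\Theta\,\frac{\overline{\chi_{\Theta,k}(l)}}{\chi_{\Theta,k}(1)}
$$
does not vanish. Here $w_\Theta=\eta_\Theta\operatorname{Re}\eta_\Theta$, where $\eta_\Theta=\sum_{\theta\in\Theta}\theta(\alpha)$ and $\alpha$ is an eigenvalue of $a$. Set $c_d=\sum_{|\Theta|=d}w_\Theta=\sum_{|\Theta|=d}(\operatorname{Re}\eta_\Theta)^2\geq 0$. Since $\alpha$ generates $\FF_{2^m}^*$, the $\eta_\Theta$ are Gauss periods, and we find the following values.
$$
\begin{array}{c|c|c|c|c}
d & \eta_\Theta & |w_\Theta| & c_d & D_d\\ \hline
2 & -1 & 1 & 1 & 7\ (m=4),\ \ 217\ (m=6)\\
3 & (-1\pm\sqrt{-7})/2 & 1/\sqrt2 & 1/2 & 1395\\
4 & -1,\ (1\pm\sqrt{-15})/2 & 1 & 3/2 & 21
\end{array}
$$
For $d=m=6$ we have $D_6=9765$. Moreover, the orthogonality relation $\sum_\chi|\chi(a)|^2=63$ gives
$$
c_6\le\sum_{|\Theta|=6}|w_\Theta|\le\sum_{|\Theta|=6}|\eta_\Theta|^2=63-6-3-8=46.
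$$

Suppose first that $l$ is unipotent, with $r\le m-2$ Jordan blocks. Let $L$ be the fixed line of a smallest Jordan block, and let $f$ be the dimension of the fixed space of $l$ on $\FF_2^m/L$. If that block has size one, then $f=r-1\le m-3$. Otherwise, $f=r\le m/2$. In both cases $f\le m/2$.

Let $d>1$ and restrict $\chi_{\Theta,k}$ to the abelian unipotent radical of the stabilizer of $L$. By (G4), only non-trivial characters of this radical occur. They correspond to the non-zero vectors of $\FF_2^m/L$, and the stabilizer permutes them transitively. So the representation is a sum of $2^{m-1}-1$ subspaces of equal dimension, which are permuted by $l$ with $2^f-1$ fixed points. Hence
$$
\frac{|\chi_{\Theta,k}(l)|}{\chi_{\Theta,k}(1)}\le\frac{2^{m/2}-1}{2^{m-1}-1}.
$$
We use this bound for $1<d<m$, Proposition \ref{prop:hook} for $d=1$, and (G5) for $d=m$. Observe that the cuspidal ratio is positive when $r=m-2$. We obtain
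\begin{align*}
T(l)&\ge1-2\cdot\frac37-\frac32\cdot\frac1{21}>0 &&(m=4),\\
T(l)&\ge1-\Bigl(3+2\cdot\frac12\Bigr)\frac7{31}-\frac{46}{31\cdot15\cdot7}>0 &&(m=6).
\end{align*}

Finally, suppose that $l$ is neither semisimple nor unipotent, and let $c(l)$ be the order of its centralizer. For $m=4$ there are two such classes, with $c(l)=6$ and $c(l)=12$. For $m=6$, the generalized eigenspace of $1$ has dimension $4$, $3$, $2$ or $0$, and $c(l)$ is at most $192\cdot3$, $8\cdot7$, $2\cdot180$ or $576$, respectively. Here $192$, $8$ and $576$ are the orders of the centralizers of transvections in $\GL_4(2)$, $\GL_3(2)$ and $\GL_3(4)$, and $180=|\GL_2(4)|$. Thus $c(l)\le576$.

Now $\sum_\chi|\chi(l)|^2=c(l)$ and $\chi_k(1)\ge2^m-2$ for $k\ge1$. Therefore, the Cauchy--Schwarz inequality gives
\begin{align*}
|T(l)-1|^2&\le12\Bigl(\frac3{14^2}+\frac2{7^2}+\frac3{21^2}\Bigr)<0.76 &&(m=4),\\
|T(l)-1|^2&\le576\Bigl(\frac5{62^2}+\frac3{217^2}+\frac4{1395^2}+\frac{46^2}{9765^2}\Bigr)<0.81 &&(m=6).
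\end{align*}
In both cases $T(l)\neq0$.
\end{proof}

We collect these results in the form in which they will be used.

\begin{defn}\label{defn:covering}
An irreducible element $a\in\GL_m(Q)$, with $m\ge1$, is a \emph{covering block} if $C_aC_a\cup C_aC_{a^{-1}}$ contains the identity and every non-scalar element of $\SL_m(Q)$.
\end{defn}

\begin{cor}\label{cor:blocks}
An irreducible element $a\in\GL_m(Q)$ is a covering block in each of the following cases:
\begin{itemize}
\item[i)] $m=1$.
\item[ii)] $m$ is an odd prime and $\det a=\pm1$.
\item[iii)] $Q=2$, $m\in\{4,6\}$ and $a$ has order $2^m-1$.
\end{itemize}
In cases ii) and iii), the characteristic polynomials of $a$ and $a^{-1}$ are coprime.
\end{cor}

\begin{proof}
Case i) is trivial. Case iii) is Proposition \ref{prop:small}, and the polynomials are coprime because $-1$ is not a power of $2$ modulo $15$ or $63$.

In case ii), let $\alpha$ be an eigenvalue of $a$ and suppose that $\alpha^{1+Q^i}\in\FF_Q$ for some $0\le i<m$. Raising it to the power $Q^i$ gives $\alpha^{Q^{2i}}=\alpha$. Thus $i=0$ and $\alpha^2\in\FF_Q$, which is impossible. Hence the polynomials are coprime, and Theorem \ref{thm:prime} applies with $b=a$. It remains to consider a regular unipotent element $l\in\GL_3(2)$. By (G5), both cuspidal ratios at $l$ equal $1/3$, so $S(a,a^{-1};l)\ge H(l)>0$.
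\end{proof}

\begin{rmk}
Irreducible elements of determinant $1$ exist for all $m\ge2$ and all $Q$. It suffices to take an eigenvalue of order $(Q^m-1)/(Q-1)$.
\end{rmk}

\section{From linear groups to classical groups}\label{sec:reduction}

Let us come back to the classical group $G$. We fix a decomposition
\begin{equation}\label{eq:frame}
V=W_1\oplus\dots\oplus W_s\oplus V_0\oplus W_s'\oplus\dots\oplus W_1',
\end{equation}
where $W_j$ and $W_j'$ are totally singular and dual to each other, and the non-degenerate subspaces $W_j\oplus W_j'$ and $V_0$ are mutually orthogonal. We require that $V_0=0$ in the symplectic case, that $\dim V_0\le1$ in the unitary case, and that $\dim V_0\in\{1,2\}$ in the orthogonal case. In particular, for a quadratic form of plus type, $V_0$ is a hyperbolic plane.

Given $a=(a_1,\dots,a_s)\in\prod_j\GL(W_j)$, let $x(a)$ be the isometry that preserves \eqref{eq:frame}, acts as $a_j$ on $W_j$ and is the identity on $V_0$. In dual bases, it acts on $W_j'$ by the inverse transpose of $a_j$, or by the inverse conjugate transpose in the unitary case. We denote this matrix by $a_j^\dagger$. The map $a\mapsto x(a)$ is a homomorphism.

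Put $\delta=\prod_j\det a_j$. In the unitary case, $\det x(a)=\delta^{1-q}$. In the orthogonal case, $x(a)$ has determinant $1$, and it lies in $\Omega(V)$ if and only if $\delta$ is a square in $\FF_q$ (see \cite[Section 4.1]{KL}).

Let $U^+$ be the unipotent radical of the stabilizer in $G$ of the flag
$$
W_1\subset W_1\oplus W_2\subset\dots\subset W_1\oplus\dots\oplus W_s,
$$
and let $U^-$ be defined in the same way from the $W_j'$.

\begin{defn}
We say that $a$ is \emph{separated} if all the $a_j$ are irreducible and the characteristic polynomials of $x(a)$ on the summands of \eqref{eq:frame} are pairwise coprime. We allow one exception: in the orthogonal case with $q$ odd, one pair of lines $W_j,W_j'$ may share the eigenvalue $-1$.

We say that $b$ is a \emph{rearrangement} of $a$ if it is obtained by permuting blocks of the same size and replacing each block $a_j$ by a conjugate of $a_j$ or of $a_j^\dagger$.
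\end{defn}

\begin{lem}\label{lem:fusion}
Let $a$ be separated with $x(a)\in G$, and let $C$ be the class of $x(a)$ in $G$. For every rearrangement $b$ of $a$, the sets $U^-x(b)$ and $x(b)U^+$ are contained in $C$.
\end{lem}

\begin{proof}
Changing the basis of $W_j$, exchanging $W_j$ with $W_j'$, and permuting subspaces $W_j\oplus W_j'$ of the same dimension are all realized by isometries. Hence $x(b)$ is conjugate to $x(a)$ in $I(V)$. To deduce that $x(b)\in C$, it is enough to check that the centralizer of $x(a)$ in $I(V)$ maps onto $I(V)/G$.

There is nothing to prove in the symplectic case. Otherwise, let $\gamma$ generate the multiplicative group of the field $\FF[a_1]$, so that $\det \gamma$ generates $\FF^*$. The isometry $x(\gamma,1,\dots,1)$ centralizes $x(a)$. In the unitary case, its image generates $I(V)/G$. In the orthogonal case, the reflection in a non-singular vector of $V_0$ also centralizes $x(a)$, and the images of these two elements generate $I(V)/G$.

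Now set $y=x(b)$, and observe that $b$ is separated. An element $v\in U^\pm$ commuting with $y$ preserves the primary components of $y$. It also acts trivially on the successive quotients of the filtration given by \eqref{eq:frame}, or of the opposite one. So $v$ is the identity on every primary component that is a summand of \eqref{eq:frame}. The only other possible component is an orthogonal hyperbolic plane in odd characteristic, which has no non-trivial unipotent isometry. Hence $v=1$.

It follows that the orbit of $y$ under conjugation by $U^\pm$ has $|U^\pm|$ elements. Since it is contained in $yU^\pm=U^\pm y$, it is the whole coset.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $a$ and $C$ be as in Lemma \ref{lem:fusion}. Suppose that every $l\in\prod_j\SL(W_j)$, each of whose components is either the identity or non-scalar, is a product of two rearrangements of $a$. Then $C^2$ contains the identity and every non-central element of $G$.

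In particular, this holds if every $a_j$ is a covering block and $a_j^\dagger$ is conjugate to $a_j^{-1}$.
\end{prop}

\begin{proof}
Choose bases of the $W_j$. Since $V_0$ supports no root subgroup, there are opposite Borel subgroups of $G$ whose unipotent radicals are
$$
N^-=U^-\,x(N_0^-),\qquad N^+=x(N_0^+)\,U^+,
$$
where $N_0^-$ and $N_0^+$ consist of the tuples of lower and upper unitriangular matrices. By Theorem \ref{thm:gauss}, every non-central element of $G$ is conjugate to some
$$
g=u^-\,x(l)\,u^+,\qquad u^\pm\in U^\pm,\quad l\in N_0^-N_0^+ .
$$
The identity has this form too. Each $l_j$ has determinant $1$ and upper left entry $1$, so it is either the identity or non-scalar. Write $l=bc$, with $b$ and $c$ rearrangements of $a$. Then, by Lemma \ref{lem:fusion},
$$
g=\bigl(u^-x(b)\bigr)\bigl(x(c)u^+\bigr)\in C^2 .
$$
The last assertion follows by factoring each $l_j$ according to Definition \ref{defn:covering}.
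\end{proof}

\section{Construction of the conjugacy classes}\label{sec:classes}

In order to choose the dimensions of the $W_j$, we will use the following observation.

\begin{lem}\label{lem:bertrand}
Every integer $n\ge3$ can be written as $n=n_0+p_1+\dots+p_t$, where $t\ge0$, $3\le n_0\le7$ and the $p_i$ are distinct odd primes larger than $n_0$.
\end{lem}

\begin{proof}
Let $n\ge8$. By Bertrand's postulate, there is a prime $p_1$ with $\lfloor n/2\rfloor<p_1<2\lfloor n/2\rfloor-2$. Then $3\le n-p_1<p_1$, and we apply induction to $n-p_1$.
\end{proof}

\subsection{Orthogonal groups}

\begin{thm}\label{thm:orthogonal}
Let $G=\Omega(V)$ with $\dim V\ge7$. There is a semisimple class $C\subseteq G$ such that $C^2$ contains the identity and every non-central element of $G$.
\end{thm}

\begin{proof}
The dimensions of the $W_j$ must add up to $n=\lfloor(\dim V-1)/2\rfloor\ge3$. Write $n$ as in Lemma \ref{lem:bertrand} and, for each $p_i$, take an irreducible block in $\SL_{p_i}(q)$. We fill the remaining $n_0$ dimensions as follows.
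\begin{itemize}
\item If $n_0\in\{3,5,7\}$, we take an irreducible block in $\SL_{n_0}(q)$.
\item If $n_0\in\{4,6\}$ and $q$ is odd, we take the negative of an irreducible element of $\SL_{n_0-1}(q)$, together with the block $(-1)$ of size one.
\item If $n_0\in\{4,6\}$ and $q>2$ is even, we take an irreducible block in $\SL_{n_0-1}(q)$, together with a block $(\lambda)$, where $\lambda\ne0,1$.
\item If $n_0\in\{4,6\}$ and $q=2$, we take an irreducible block in $\GL_{n_0}(2)$ of order $2^{n_0}-1$.
\end{itemize}
By Corollary \ref{cor:blocks}, all of them are covering blocks. They have distinct sizes and none has the eigenvalue $1$, so the last assertion of that corollary shows that the resulting tuple $a$ is separated. The product of the determinants is a square, so $x(a)\in\Omega(V)$. Finally, $a_j^\dagger$ is conjugate to $a_j^{-1}$, because every matrix is conjugate to its transpose. Hence Proposition \ref{prop:criterion} applies.
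\end{proof}

\begin{ex}
For $\Omega_8^\pm(2)$, there is a single block of size $3$ and $C$ consists of elements of order $7$. For $\Omega_{20}^\pm(2)$, we have $n=9=4+5$ and $C$ consists of elements of order $15\cdot31$.
\end{ex}

\subsection{Unitary groups}

In the unitary case, a new kind of block of size two is available, since $a^\dagger$ need not be conjugate to $a^{-1}$.

\begin{thm}\label{thm:unitary}
Let $G=\SU(V)$ with $\dim V\ge3$, other than $\SU_3(2)$ and $\SU_3(3)$. There is a semisimple class $C\subseteq G$ such that $C^2$ contains the identity and every non-central element of $G$.
\end{thm}

\begin{proof}
Now the dimensions of the $W_j$ must add up to $n=\lfloor\dim V/2\rfloor$. If $n=1$, then $q\ge4$, and we apply Proposition \ref{prop:criterion} to a single block $(\lambda)$ with $\lambda\in\FF_q\setminus\{0,\pm1\}$.

If $n=2$, set $n_0=2$ and $t=0$. If $n\ge3$, write $n$ as in Lemma \ref{lem:bertrand}. For each odd prime $m$ among $n_0,p_1,\dots,p_t$, take an irreducible block $a_j\in\SL_m(q)$. It remains irreducible over $\FF_{q^2}$, so it is a covering block of $\GL_m(q^2)$. Since its entries lie in $\FF_q$, the matrix $a_j^\dagger$ is conjugate to $a_j^{-1}$. If $n_0$ is odd, Proposition \ref{prop:criterion} finishes the proof.

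Suppose that $n_0\in\{2,4,6\}$. Let $\alpha\in\FF_{q^4}$ have order $q^2+1$, and let $h\in\SL_2(q^2)$ have eigenvalues $\alpha^{\pm1}$. Then $h^\dagger$ has eigenvalues $\alpha^{\pm q}$. The only powers of $\alpha$ that can lie in $\FF_{q^2}$ are $\pm1$, and $q^2+1$ divides none of $4$, $4q$ and $2(q\pm1)$. Therefore
\begin{equation}\label{eq:alpha}
\alpha^2,\ \alpha^{2q},\ \alpha^{q+1},\ \alpha^{q-1}\notin\FF_{q^2}.
\end{equation}
In particular, $h$ is irreducible and Theorem \ref{thm:prime} applies to the pair $(h,h^\dagger)$. Thus, every non-scalar element of $\SL_2(q^2)$ lies in $C_hC_{h^\dagger}$. Moreover, the identity lies in $C_hC_h$.

Let $\xi\in\FF_{q^2}$ have order $q+1\ge3$. Let $\Lambda$ be $\{1\}$, $\{\xi,\xi^{-1}\}$ or $\{1,\xi,\xi^{-1}\}$ according as $n_0$ is $2$, $4$ or $6$. We complete the tuple $a$ with the blocks $\zeta h$, for $\zeta\in\Lambda$. We have $(\zeta h)^\dagger=\zeta h^\dagger$ and, by \eqref{eq:alpha}, the eigenvalues $\zeta\alpha^{\pm1}$, $\zeta\alpha^{\pm q}$, for $\zeta\in\Lambda$, are pairwise distinct. So $a$ is separated. The product of the determinants of the blocks is $1$, so $x(a)\in\SU(V)$.

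It remains to check the hypothesis of Proposition \ref{prop:criterion}. The components of $l$ of odd size are factored as before. Let $l_\zeta$ be the component in the position of $\zeta h$, and write $l_\zeta=b_\zeta c_\zeta$ with $b_\zeta\in C_h$ and $c_\zeta\in C_h\cup C_{h^\dagger}$. Then
$$
l_\zeta=(\zeta b_\zeta)(\zeta^{-1}c_\zeta).
$$
Since $\Lambda$ is closed under inversion, both resulting tuples are rearrangements of $a$.
\end{proof}

\subsection{Symplectic groups}

For symplectic groups, a single block is enough, as in \cite{Nielsen}. The reason is that the Gauss decomposition can be chosen with semisimple middle term, so that Lemma \ref{lem:gow} suffices. Let $\omega$ be the alternating form on $V$.

We will use the following consequence of the classification of isometries \cite{Wall,Huppert}. If $g\in\Sp(V)$, then $V$ is an orthogonal sum of $g$-invariant subspaces, each of which is either a cyclic $\FF[g]$-module or a sum of two Jordan blocks of the same size with the same eigenvalue $\pm1$.

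\begin{lem}\label{lem:lagrangian}
Let $g\in\Sp(V)$. There is a lagrangian subspace $W$ on which the form $\beta(w,w')=\omega(gw,w')$ is symmetric, and whose radical $R=\{w\in W:gw\in W\}$ is spanned by eigenvectors of $g$ with eigenvalues $\pm1$. Moreover, $\beta\neq0$ unless $V$ is an orthogonal sum of planes on each of which $g=\pm1$.
\end{lem}

\begin{proof}
We may suppose that $V$ is one of the summands above. The algebra $\mathcal A=\FF[g+g^{-1}]$ consists of self-adjoint maps and satisfies $\FF[g]=\mathcal A+g\mathcal A$. It is spanned by $1$ and the elements $g^i+g^{-i}$, so $\mathcal Av$ is isotropic for every $v\in V$. Furthermore,
$$
\beta(w,w')-\beta(w',w)=\omega\bigl((g+g^{-1})w,w'\bigr),
$$
so $\beta$ is symmetric on every isotropic $\mathcal A$-submodule. If $V=\FF[g]v$, take $W=\mathcal Av$. Then $V=W+gW$, so $W$ is lagrangian and $R=0$.

Otherwise, after changing the sign of $g$, the space $V$ is free of rank two over $\FF[y]/(y^k)$, where $y=g-1$. The algebra $\mathcal A$ is generated by $g^{-1}y^2$. Hence the non-zero elements of $\mathcal A$ have even order in $y$, and those of $\mathcal Ay$ and $\mathcal A(g^{-1}-1)$ have odd order. Choose $v_1\notin yV$. Put $X=\mathcal Av_1$ if $k$ is even, and $X=\mathcal A(g^{-1}-1)v_1$ if $k$ is odd. By parity, $X$ meets $\ker y=(yV)^\perp$ trivially, so $X^\perp+yV=V$. Therefore, we can complete $v_1$ to a basis $v_1,v_2$ of the module $V$ with $v_2\in X^\perp$.

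If $k$ is even, $W=\mathcal Av_1\oplus\mathcal Av_2$ is isotropic and $V=W+gW$, so we conclude as before. If $k$ is odd, $W=\mathcal Av_1\oplus\mathcal Ayv_2$ is isotropic of dimension $k$. By parity, $W\cap yW=0$, so $R=W\cap\ker y=\langle y^{k-1}v_1\rangle$. In this case $\beta=0$ only if $k=1$.
\end{proof}

\begin{thm}\label{thm:symplectic}
Let $G=\Sp_{2n}(q)$ with $n\ge2$ and $(n,q)\ne(2,2)$. There is a semisimple class $C\subseteq G$ such that, for every $g\in G$, either $g$ or $-g$ lies in $C^2$.
\end{thm}

\begin{proof}
Let us say that $l\in\GL(W)$ is a \emph{compression} of $g$ if $V=W\oplus W'$, with $W$ and $W'$ lagrangian, and $(g-l)W\subseteq W'$. In that case $l$ is the upper left block of $g$, so $g\in U^-x(l)U^+$ for this decomposition. We claim that every $g$ has a semisimple compression of determinant $1$.

Take $W$ as in Lemma \ref{lem:lagrangian}, write $W=W_0\oplus R$, and let $l=l_0\oplus g|_R$, where $l_0\in\GL(W_0)$ is self-adjoint for $\beta$. For $w,w'\in W$ we have
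$$
\omega\bigl((g-l)w,(g-l)w'\bigr)=\beta(w',lw)-\beta(w,lw')=0.
$$
Also, $(g-l)w\in W$ forces $w\in R$, and then $(g-l)w=0$. So $(g-l)W$ is isotropic and meets $W$ trivially. Hence it lies in a lagrangian complement of $W$, and $l$ is a compression. If $q$ is even, the choice $l_0=1$ gives $l=1$. If $q$ is odd and $\beta\ne0$, we take $l_0$ to be the identity or an orthogonal reflection, in such a way that $\det l=1$. Then $l^2=1$, so $l$ is semisimple.

There remains the case in which $q$ is odd and $V$ is an orthogonal sum of planes on which $g=\pm1$. It is enough to prove the claim for one of $\pm g$, so we may suppose that $g\ne-1$. If the number of planes with $g=-1$ is even, take $l=g|_W$. If it is odd, split off one plane of each sign and treat the complement in the same way. The sum of these two planes can be written as $E\oplus E$, with form $\omega_E\oplus(-\omega_E)$ and $g=(1,-1)$. Choose $\iota\in\SL(E)$ with $\iota^2=-1$. For the complementary lagrangians $\{(e,e)\}$ and $\{(e,\iota e)\}$, the compression is $-\iota$, which is semisimple of determinant $1$.

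Thus one of $\pm g$ has a semisimple compression $l$ of determinant $1$, which is all that we need from the claim. By construction, $l$ is either non-scalar or $\pm1$. After changing the sign of $g$ again if necessary, $l$ is non-scalar or the identity.

Now let $a\in\GL_n(q)$ be irreducible of order $q^n-1$. It is separated, because $q^n-1>q^i+1$ for $0\le i<n$. By Witt's theorem, the class $C$ of $x(a)$ does not depend on the pair $W,W'$. By Lemma \ref{lem:gow} we have $l\in C_aC_{a^{-1}}$, so $l$ is a product of two rearrangements of $a$. Finally, Lemma \ref{lem:fusion} gives $U^-x(l)U^+\subseteq C^2$.
\end{proof}

\subsection{The main theorem}

Putting together the three cases, we obtain the result stated in the introduction.

\begin{thm}\label{thm:main}
Every finite simple classical group is the square of one of its conjugacy classes.
\end{thm}

\begin{proof}
For $\PSL_n(q)$, this is Lev's theorem \cite{Lev93}. The group $\SU_3(3)$ has order $6048$, so it is covered by \cite{Karni}. Every other simple classical group is $G/Z(G)$, with $G$ as in Theorem \ref{thm:orthogonal}, \ref{thm:unitary} or \ref{thm:symplectic}. In each case, $C^2$ meets every coset of $Z(G)$. Hence the image of $C$ is a conjugacy class whose square is $G/Z(G)$.
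\end{proof}

\section*{Future work}

\subsection*{Exceptional groups}
Theorem \ref{thm:gauss} holds for all the groups of Lie type, so Theorem \ref{thm:prime} can also be applied to Levi subgroups of the exceptional ones. However, over the smallest fields, a Levi subgroup whose factors have prime degree need not contain a suitable regular element. It would be interesting to find a treatment of these groups that requires no machine computation.

\subsection*{Irreducible classes in composite degree}
We have used composite degrees only in Proposition \ref{prop:small}. A natural question is whether the conclusion of Theorem \ref{thm:prime} holds for every $m$, up to a short list of exceptions. In that case, one block would be enough for almost all the orthogonal groups.

\end{document}
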